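\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Avg}{\operatorname{Avg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\ve}{\varepsilon}

\title[Host's theorem for geodesic flows]{Host's theorem for continued fractions, spaces of lattices and rank one invariant subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be a probability measure on the circle which is invariant and ergodic under multiplication by an integer and has positive entropy. We prove that for every translation surface $q$ whose orbit closure has rank one, $\sigma$-almost every point on the horocycle through $q$ equidistributes under the geodesic flow. The same holds on every finite area hyperbolic surface and, under the natural entropy hypothesis, on the space of lattices in every dimension. In particular $\sigma$-almost every number has a normal continued fraction expansion, and so does its image under any given $C^1$ diffeomorphism. No independence or mixing of the digits is assumed. For translation surfaces, the proof uses the local model with which Chaika, Weiss and Ygouf treated the horocycle flow in rank one.
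\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G=\SL_2(\R)$ act on a stratum of translation surfaces, or on its quotient by a lattice, and write
\[
u_\theta=\begin{pmatrix}1&\theta\\0&1\end{pmatrix},\qquad g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}.
\]
A point $q$ is \emph{generic} if $(g_tq)_{t\ge0}$ equidistributes for the natural measure on $\overline{Gq}$. For every $q$, the point $u_\theta q$ is generic for Lebesgue almost every $\theta$; for translation surfaces this is a theorem of Chaika and Eskin \cite{CE}. On the modular surface, genericity of $u_\theta\Z^2$ implies that the continued fraction expansion of $\theta$ is normal.

Now let $\sigma$ be invariant and ergodic under $\theta\mapsto b\theta \bmod 1$, with positive entropy. Host \cite{Host} proved that $\sigma$-almost every number is normal in each base coprime to $b$. Can the second base be replaced by continued fractions, or more generally by a geodesic flow? For this question see \cite{EFS,Shi,HS}. We answer it affirmatively for all finite area hyperbolic surfaces and all rank one invariant subvarieties. The latter include Teichm\"uller curves, loci of torus covers and eigenform loci, with Rel of any dimension. We do not treat higher rank; see Remark \ref{rem:rank}.

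Here is a description of the results, whose precise statements are in \S\ref{sec:generic} and \S\ref{sec:host}. We work with \emph{digit measures}. These are the images of arbitrary ergodic shift-invariant measures under the coding map of a self-similar set, with no separation condition. Theorem \ref{thm:main} says that if $\sigma$ is a digit measure of positive dimension and $f$ is a $C^1$ diffeomorphism, then for every $q$ the point $u_{f(\theta)}q$ is generic for $\sigma$-almost every $\theta$. It also covers $\SL_{d+1}(\R)/\SL_{d+1}(\Z)$ and digit measures on $\R^d$ whose projections to lines have positive dimension. Theorem \ref{thm:host} applies this to ergodic $\times b$-invariant measures on $\R^d/\Z^d$ which have positive entropy on every circle quotient. Corollary \ref{cor:cf} gives the Diophantine consequences.

Our local model in rank one comes from the work of Chaika, Weiss and Ygouf \cite{CWY} on the horocycle flow, itself modeled on Ratner's \cite{Ratner}. They use that a rank one subvariety looks locally like the group $G\ltimes\mathrm{Rel}$, although this group does not act on it, so that the displacement between nearby points is sheared linearly. A drift argument then gives a weak classification of measures. Bounds on the frequency of passage near singular sets turn it into statements about individual orbits.

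Our limit measures come with no horocycle invariance. All we know is that the position is independent of the future digits once the past digits are given. We show that shearing cannot lower small scale entropy on average (Proposition \ref{prop:shear}), and deduce that the same independence holds with past and future exchanged (Proposition \ref{prop:reverse}). Two digit sequences with the same distant future and nearby pasts then carry measures which are close to each other and are also horocycle translates of each other. This gives horocycle invariance (Theorem \ref{thm:class}).

The closest earlier results are of two kinds. Einsiedler, Fishman and Shapira \cite{EFS} proved that almost every point of a measure as in Host's theorem contains every finite pattern in its continued fraction expansion. Shi \cite{Shi} proved that the averaged translates of such a measure on the modular surface can only accumulate on multiples of Haar measure, leaving open a loss of mass. These arguments use arithmetic measure rigidity \cite{Lin}, which is unavailable for nonarithmetic lattices or in moduli space. On the other hand, Simmons and Weiss \cite{SW}, building on Benoist and Quint \cite{BQ1}, proved genericity in spaces of lattices for self-similar measures, whose digits are independent. See \cite{PS} for Markov digits, and \cite{PSS,BHZ} for more general and effective results with independent digits.

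Several tools are borrowed. For independent steps, the analogue of Proposition \ref{prop:reverse} is the stiffness criterion of Brown, Eskin, Filip and Rodriguez Hertz \cite[\S1.1]{BEFR}, which they prove by a different method. Proposition \ref{prop:shear} combines an entropy form of the multislicing of B\'enard and He \cite{BH} with the subspace condition for Brascamp--Lieb inequalities \cite{BCCT}. Conditioning on the past and using martingale differences follows \cite{HS,Hochman}. The nondivergence estimates adapt \cite{EMa,BQ2} for lattices and \cite{KMS,MW} for translation surfaces.

\section{Locally homogeneous spaces and digit measures}

\subsection{The spaces}
Fix $d\ge1$ and let $G=\SL_{d+1}(\R)$. For $\theta\in\R^d$ and $t\in\R$ put
\[
u_\theta=\begin{pmatrix}I_d&\theta\\0&1\end{pmatrix},\qquad g_t=\operatorname{diag}(e^t,\dots,e^t,e^{-dt}),
\]
and let $U=\{u_\theta\}$ and $A=\{g_t\}$. We consider three kinds of $G$-spaces $\M$:
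\begin{itemize}
\item[(a)] $d=1$ and $\M$ is a rank one invariant subvariety, consisting of area one translation surfaces with labeled singularities;
\item[(b)] $d=1$ and $\M=G/\Gamma$ for a lattice $\Gamma$;
\item[(c)] $\M=\SL_{d+1}(\R)/\SL_{d+1}(\Z)$.
\end{itemize}
For the terminology in (a) see \cite[\S2]{CWY}. We write $m_\M$ for the natural $G$-invariant probability measure.

\begin{thm}[\cite{EM,EMM}]\label{thm:EM}
In a stratum, the $G$-orbit closures are the invariant subvarieties. There are countably many of them, and each closed $G$-invariant set is a finite union of them. Each $AU$-invariant probability measure is a countable convex combination of their measures $m_\N$.
\end{thm}

In cases (b) and (c) the only $AU$-invariant probability measure is $m_\M$. Indeed, by mixing, the $g_t$-translates of a ball in any $U$-orbit equidistribute.

In cases (b) and (c) let $X=\M$. In case (a), take an irreducible component of the preimage of $\M$ in the marked stratum. Let $X$ be its quotient by a finite index subgroup of its stabilizer which acts freely. Then $X$ is a manifold and $X\to\M$ is proper, surjective and $G$-equivariant.

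A \emph{singular set} is the preimage in $X$ of an invariant subvariety $\N\subsetneq\M$. A point of it is \emph{regular} if the set is a submanifold of dimension $\dim\N$ near that point. The regular points form a $G$-invariant set, and the other points lie in finitely many singular sets of smaller dimension.

\subsection{Local structure}
In case (a) let $\mathfrak R$ be the Rel space of $\M$, which is a sum of copies of the standard representation of $G$, and put $L=G\ltimes\mathfrak R$. Otherwise put $L=G$. Let $V$ be the Lie algebra of $L$, with the adjoint action of $G$ and a fixed inner product.

Each $x\in X$ has a chart $\psi_x$ defined near the identity of $L$. In cases (b) and (c) it is $\psi_x(h)=hx$. In case (a) the same formula is read in period coordinates; this is a chart because the rank is one \cite[\S2.3]{CWY}. Transition maps are right translations, and
\begin{equation}\label{eq:equiv}
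g\,\psi_x(h)=\psi_{gx}(ghg^{-1}).
\end{equation}
Thus all tangent spaces are identified with $V$, and the derivative of $g$ is its linear action on $V$. The right-invariant metric on $L$ gives a Riemannian metric on $X$, possibly incomplete, for which each $g$ is bi-Lipschitz.

Fix a small $r_0>0$. Let $r(x)$ be the supremum of the $r\le r_0$ for which $\psi_x$ embeds the ball of radius $r$. This function is $1$-Lipschitz, and \eqref{eq:equiv} gives
\begin{equation}\label{eq:radius}
|\log r(gx)-\log r(x)|\le C\dist(g,e).
\end{equation}
Call a Borel family of sets $B_\ve(x)$ \emph{round} if, for some $C$, all $x$ and all small $\ve$,
\[
B(x,\ve r(x)/C)\subset B_\ve(x)\subset B(x,C\ve r(x)).
\]

\begin{lem}\label{lem:cover}
Let $\eta,\eta'$ be finite measures on $X$ and let $B_\ve,B'_\ve$ be round. For small $\ve$,
\[
\int\frac{\eta'(B'_\ve(x))}{\eta(B_\ve(x))}\,d\eta(x)\le C'\eta'(X),
\]
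where $C'$ depends only on the roundness constants and $\dim X$. If $\eta'\ll\eta$, then $\eta'(B_\ve(x))/\eta(B_\ve(x))\to d\eta'/d\eta$ in $L^1(\eta)$ as $\ve\to0$.
\end{lem}

\begin{proof}
By Fubini's theorem it suffices to bound, for each $y$, the integral of $1/\eta(B_\ve(x))$ over $\{x:y\in B'_\ve(x)\}$. This set lies in $B(y,2C\ve r(y))$, where $r$ is comparable to $r(y)$. It is therefore covered by boundedly many sets $Q$ with $Q\subset B_\ve(x)$ for all $x\in Q$, and each $Q$ contributes at most $1$. The second assertion is clear for densities in $C_c(X)$, and the first extends it to $L^1(\eta)$.
\end{proof}

\subsection{Digit measures}
Fix finitely many maps $\phi_i(\theta)=\rho_i\theta+c_i$ of $\R^d$, with $0<\rho_i<1$. Let $\Omega$ be the space of two-sided sequences of indices, $S$ the shift, and $\PP$ an ergodic $S$-invariant probability measure. We call $\omega^-=(\omega_k)_{k<0}$ the past and $\omega^+=(\omega_k)_{k\ge0}$ the future. Write $w=w_n(\omega)$ for the word $\omega_0\cdots\omega_{n-1}$, and put
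\[
\phi_w=\phi_{\omega_0}\circ\dots\circ\phi_{\omega_{n-1}},\qquad\theta_w=\phi_w(0),\qquad\theta(\omega)=\lim_{n\to\infty}\theta_{w_n}.
\]

\begin{defin}
The law $\sigma$ of $\theta(\omega)$ is a \emph{digit measure}. It is \emph{nondegenerate} if its image under each nonzero linear functional has positive dimension.
\end{defin}

By Feng and Hu \cite{FH}, digit measures are exact dimensional: $\log\sigma(B(\theta,r))/\log r$ converges $\sigma$-almost everywhere to a constant as $r\to0$. Hence their Hausdorff and entropy dimensions agree. Images under functionals are again digit measures. For $d=1$, nondegenerate simply means $\dim\sigma>0$.

Define $t_i>0$ by $\rho_i=e^{-(d+1)t_i}$, let $t_w=\sum_{k<n}t_{\omega_k}$, and let $\lambda=\E\,t_{\omega_0}$. As in \cite{SW}, put $p_i=g_{t_i}u_{c_i}$ and $p_w=p_{\omega_{n-1}}\cdots p_{\omega_0}$. Then
\begin{equation}\label{eq:pw}
p_w=g_{t_w}u_{\theta_w}=u_{-\theta(S^n\omega)}\,g_{t_w}u_{\theta(\omega)}.
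\end{equation}
We write $H$ for Shannon entropy and $I$ for mutual information. Our only substitute for independence of the digits is the general fact that
\begin{equation}\label{eq:mutual}
I(w_n;\omega^-)=I\big(w_n;(\omega_k)_{k\ge n}\big)=H(w_n)-n\,h_{\PP}(S)=o(n).
\end{equation}
Let $\sigma^\omega$ be the conditional law of $\theta$ given $\omega^-$. Let $\kappa_\delta(\omega)$ be the supremum of the $\sigma^\omega$-measures of $\delta$-neighborhoods of affine hyperplanes.

\begin{lem}\label{lem:diffuse}
If $\sigma$ is nondegenerate, then $\E\kappa_\delta\to0$ as $\delta\to0$. Moreover, almost surely $\sigma^\omega$ gives no mass to the zero set of any nonzero polynomial.
\end{lem}

\begin{proof}
Suppose that $\sigma^\omega$ charges a proper affine subspace with positive probability, and let $k$ be the least dimension for which this happens. Almost surely only countably many $k$-dimensional subspaces are charged, and their pairwise intersections are null. If $\theta(\omega)$ lies in such a subspace $Q$, then almost surely $\phi_{\omega_0}^{-1}Q$ is charged by $\sigma^{S\omega}$ and contains $\theta(S\omega)$. By ergodicity, $\theta(\omega)$ almost surely lies in a charged $k$-dimensional subspace, whose direction is constant.

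Hence there is a functional $\xi\ne0$ such that $\xi(\theta)$ has a purely atomic law given the past. At resolution $e^{-n}$, its entropy given the past is then $o(n)$, by bounded convergence. At this resolution it is determined, up to boundedly many choices, by $O(n)$ digits. So by \eqref{eq:mutual} its unconditional entropy is also $o(n)$, contradicting nondegeneracy. Thus almost surely no hyperplane is charged, and $\kappa_\delta\to0$ by compactness.

Fix $\delta$ with $\PP(\kappa_\delta<1/2)>0$. For almost every past, almost every future has $\kappa_\delta(S^n\omega)<1/2$ infinitely often. Fix such a past, and suppose that $\sigma^\omega$ charges a compact piece $Z$ of a $C^1$ hypersurface. By martingale convergence, $\sigma^{S^n\omega}(\phi_{w_n}^{-1}Z)\to1$ for almost every future with $\theta(\omega)\in Z$. On bounded sets, $\phi_{w_n}^{-1}Z$ is within $o(1)$ of a hyperplane, which is a contradiction. Countably many such pieces cover the zero set of a nonzero polynomial.
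\end{proof}

\medskip
\noindent{\bf Standing assumption.} In \S\S\ref{sec:class}--\ref{sec:generic}, $\sigma$ is nondegenerate.

\section{Weak classification of adapted measures}\label{sec:class}
Let $T(\omega,x)=(S\omega,p_{\omega_0}x)$. A $T$-invariant probability measure $\nu$ on $\Omega\times X$ with marginal $\PP$ has conditional measures $\nu_\omega$ on $X$, and these satisfy $\nu_{S\omega}=p_{\omega_0}\nu_\omega$.

\begin{defin}
Such a measure $\nu$ is \emph{adapted} if $\nu_\omega$ depends only on $\omega^-$. Equivalently, $x$ and $\omega^+$ are independent given $\omega^-$.
\end{defin}

\subsection{Entropy under shearing}
Let $a_1>\dots>a_k$ be the weights of $g_t$ on $V$. Let $F_j$ be the sum of the weight spaces of weight less than $a_j$, and put $F_j^\theta=u_\theta^{-1}F_j$. For a subspace $W\subset V$ let
\[
\chi_\theta(W)=a_1\dim W-\sum_{j<k}(a_j-a_{j+1})\dim(W\cap F_j^\theta).
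\]
This is the exponential rate at which $g_tu_\theta$ expands volume on $W$.

\begin{lem}\label{lem:poly}
There is $D$ such that for every subspace $W$, the set $\{\theta:\chi_\theta(W)<0\}$ lies in the zero set of a nonzero polynomial of degree at most $D$.
\end{lem}

\begin{proof}
Let $v$ be the wedge product of a basis of $W$. Then $\chi_\theta(W)$ is the largest weight occurring in $u_\theta v$. The span of $Uv$ contains a nonzero $U$-fixed vector, since $U$ is unipotent. Such a vector involves only nonnegative weights: the generator of $A$ is the sum of the diagonal generators of the copies of $\SL_2$ in coordinates $(i,d+1)$, and their upper unipotent subgroups lie in $U$. So some coordinate of $u_\theta v$ of nonnegative weight is a nonzero polynomial in $\theta$. Its degree is bounded in terms of $V$.
\end{proof}

Let $D'$ be the dimension of the space of polynomials of degree at most $D$. Points $\theta_1,\dots,\theta_N$ are in \emph{general position} if no nonzero polynomial in this space vanishes at $D'$ of them. Independent samples from a measure which charges no zero set of a nonzero polynomial are almost surely in general position.

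Let $\D_\ell$ be the partition of $V$ into cubes of side $e^{-\ell}$. Let $\D_\ell^F$ be its pullback under the orthogonal projection with kernel $F$. Fix a Banach limit $\Avg$ on bounded sequences indexed by $\ell\in\mathbb N$. For a compactly supported probability measure $\tau$ on $V$ and $g\in G$, put
\[
\Delta_\tau(g)=\Avg\big[H_\tau(g^{-1}\D_\ell)-H_\tau(\D_\ell)\big].
\]
We repeatedly use that $H(\mathcal P\mid\mathcal Q)\le\log C$ when each atom of $\mathcal Q$ meets at most $C$ atoms of $\mathcal P$. For instance,
\begin{equation}\label{eq:lip}
|\Delta_\tau(hg)-\Delta_\tau(g)|\le C(1+\dist(h,e)).
\end{equation}

\begin{prop}\label{prop:shear}
There is $C$, depending only on $V$, such that for $\theta_1,\dots,\theta_N$ in general position,
\[
\liminf_{t\to\infty}\ \inf_\tau\ \frac1{Nt}\sum_{i=1}^N\Delta_\tau(g_tu_{\theta_i})\ge-\frac CN.
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} We reduce to projections. Let $m=\lfloor\sqrt t\rfloor$, and for a subspace $F$ put
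\[
\pi(F)=\frac1m\Avg H_\tau(\D^F_{\ell+m}\mid\D_\ell),\qquad \mu(F)=\pi(0)-\pi(F).
\]
Fix $\theta=\theta_i$. Let $b_j$ be the multiple of $m$ nearest to $a_jt$. For multiples $b$ of $m$ in $[b_k,b_1]$ define
\[
\mathcal R_b=\bigvee_{j=1}^k\D^{F_j^\theta}_{\ell+\min(b_j,b)}.
\]
Then $H(\mathcal R_{b_k})=H(\D_{\ell+b_k})+O(1)$ and $H(\mathcal R_{b_1})=H((g_tu_\theta)^{-1}\D_\ell)+O(m)$. Each of $\mathcal R_{b+m}$ and $\D_{\ell+b}$ determines $\mathcal R_b$ up to boundedly many choices. So for $b_{j+1}\le b<b_j$,
\[
H(\mathcal R_{b+m})-H(\mathcal R_b)\ge H\big(\D^{F_j^\theta}_{\ell+b+m}\mid\D_{\ell+b}\big)-O(1).
\]
Also $\Avg[H(\D_{\ell+m})-H(\D_\ell)]=m\pi(0)+O(1)$. Summing over $b$ and applying $\Avg$ gives
\begin{align}
\frac1t\Delta_\tau(g_tu_\theta)&\ge a_k\pi(0)+\sum_{j<k}(a_j-a_{j+1})\pi(F_j^\theta)-O(t^{-1/2})\notag\\
&=a_1\mu(V)-\sum_{j<k}(a_j-a_{j+1})\mu(F_j^\theta)-O(t^{-1/2}),\label{eq:slice}
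\end{align}
uniformly in $\tau$.

\textbf{Step 2.} Take a sequence of pairs $(t,\tau)$ realizing the lower limit. Pass to a subnet along which the bounded functions $\mu$ converge pointwise, and call the limit $\mu$ again. The projections with kernels $F$ and $F'$ together determine the one with kernel $F\cap F'$, and each determines the one with kernel $F+F'$. For the partitions this holds up to a number of choices depending only on $F$ and $F'$. Since $m\to\infty$, submodularity of entropy gives
\begin{equation}\label{eq:super}
\mu(F)+\mu(F')\le\mu(F+F')+\mu(F\cap F').
\end{equation}
Likewise $\mu(0)=0$, and $0\le\mu(F')-\mu(F)\le\dim F'-\dim F$ when $F\subset F'$.

\textbf{Step 3.} We compare $\mu$ with an approximate Harder--Narasimhan filtration. Fix $\ve>0$ and let $W_0=0$. Given $W_{l-1}\ne V$, put
\[
\alpha_l=\sup_{W\supsetneq W_{l-1}}\frac{\mu(W)-\mu(W_{l-1})}{\dim W-\dim W_{l-1}}\in[0,1],
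\]
and choose $W_l$ attaining this up to $\ve$. Stop when $W_l=V$, and then set $\alpha_{l+1}=0$. The numbers $\beta_l=\alpha_l-\alpha_{l+1}$ satisfy $\beta_l\ge-\ve\dim V$ and $\sum\beta_l=\alpha_1\le1$. For any $F$, \eqref{eq:super} gives
\begin{align*}
\mu(F\cap W_l)-\mu(F\cap W_{l-1})&\le\mu\big((F\cap W_l)+W_{l-1}\big)-\mu(W_{l-1})\\
&\le\alpha_l\big(\dim(F\cap W_l)-\dim(F\cap W_{l-1})\big).
\end{align*}
Hence $\mu(F)\le\sum_l\beta_l\dim(F\cap W_l)$, and for $F=V$ equality holds up to $O(\ve)$. By \eqref{eq:slice}, the lower limit in the statement is at least
\[
\sum_l\beta_l\cdot\frac1N\sum_{i=1}^N\chi_{\theta_i}(W_l)-O(\ve).
\]
By Lemma \ref{lem:poly} and general position, each inner average is at least $-C/N$. Now let $\ve\to0$.
\end{proof}

\subsection{Exchanging past and future}

\begin{prop}\label{prop:reverse}
If $\nu$ is adapted, then $\nu_\omega$ is almost surely equal to a function of $\omega^+$.
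\end{prop}

\begin{proof}
Let $(\omega,x)$ have law $\nu$. Fix $n$, and put $w=w_n(\omega)$ and $z=p_wx$. The points $x$ and $z$ have the same law $\eta$. Let $\eta_w$ be the law of $x$ given $w$. Both $\eta_w$ and $p_w\eta_w$ are at most $\eta/\PP(w)$.

\textbf{Step 1.} We express $I(w;z)-I(w;x)$ through measures of small sets. Put $B(x)=B(x,e^{-\ell}r(x))$ and $B^w(x)=p_w^{-1}B(p_wx)$. These families are round by \eqref{eq:radius}. We have
\[
\log\frac{\eta(B(x))}{\eta(B(z))}=\log\frac{\eta(B(x))}{\eta(B^w(x))}+\log\frac{\eta(B^w(x))}{\eta_w(B^w(x))}+\log\frac{p_w\eta_w(B(z))}{\eta(B(z))}.
\]
By Lemma \ref{lem:cover}, the three ratios on the right and their inverses have means bounded independently of $\ell$. So their logarithms are bounded in $L^2$. The left side is an integrable difference of two identically distributed variables, so by truncation it has mean zero. By Lemma \ref{lem:cover}, the means of the last two terms tend to $-I(w;x)$ and $I(w;z)$. Writing $J_\ell(w,x)$ for the first term on the right, we get
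\begin{equation}\label{eq:balance}
I(w;z)=I(w;x)-\lim_{\ell\to\infty}\E J_\ell.
\end{equation}

\textbf{Step 2.} We localize. Partition $X$ into countably many small Borel sets $O$, on each of which the finitely many functions $x\mapsto\PP(w\mid x)$ are nearly constant. The functions $J_\ell(w,\cdot)$ are bounded in $L^2(\eta)$. So we may replace $\PP(w\mid x)$ by $\PP(w\mid O)$, and then discard all but finitely many $O$, while changing $\E J_\ell$ by at most $1$.

Let $\tau_O$ be the normalized restriction of $\eta$ to $O$, viewed on $V$ through the chart $\psi_{x_O}\circ\exp$ at a point $x_O\in O$. By Lemma \ref{lem:cover}, replacing $\eta$ by $\tau_O$ in $J_\ell$ changes its integral over $O$ by $o(1)$ as $\ell\to\infty$. Take the sets $O$ small enough in terms of $n$. By \eqref{eq:equiv}, for $x\in O$ and large $\ell$, the set $B(x)$ is then comparable to a Euclidean ball of radius $e^{-\ell}r(x_O)$. The set $B^w(x)$ is comparable to the image under the linear map $p_w^{-1}$ of a ball of radius $e^{-\ell}r(p_wx_O)$. The comparison constants do not depend on $n$.

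The argument of Lemma \ref{lem:cover} in $V$, with Jensen's inequality, shows that the $\tau_O$-mean of $-\log\tau_O$ of such sets is the entropy of the corresponding partition, up to $O(1)$. Write $\tau(x)=\tau_O$ for $x\in O$, and let $\tau(x)$ be a Dirac mass on the discarded set. Applying $\Avg$ gives
\[
\lim_{\ell\to\infty}\E J_\ell\ge\E\,\Delta_{\tau(x)}(p_w)-C\big(1+\E|\log r(x)-\log r(z)|\big),
\]
with $C$ independent of $n$. The variables $\log r(x)-\log r(z)$ are $O(n)$ and form a tight family, so the error term is $o(n)$.

\textbf{Step 3.} We show that $I(w;z)=o(n)$. By \eqref{eq:pw}, \eqref{eq:lip} and the ergodic theorem, replacing $p_w$ by $g_{\lambda n}u_{\theta(\omega)}$ in the last display costs $o(n)$. Let $\theta_1,\dots,\theta_N$ be copies of $\theta(\omega)$ which are independent given $x$. Since $\nu$ is adapted, the law of $\theta(\omega)$ given $x$ is an average of the measures $\sigma^\omega$. By Lemma \ref{lem:diffuse}, the $\theta_i$ are almost surely in general position. Proposition \ref{prop:shear} and Fatou's lemma give
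\[
\E\,\Delta_{\tau(x)}(g_{\lambda n}u_{\theta(\omega)})\ge\E\,\inf_\tau\frac1N\sum_i\Delta_\tau(g_{\lambda n}u_{\theta_i})\ge-\frac{C\lambda n}N-o(n).
\]
Measurability causes no difficulty: by \eqref{eq:lip} we may round the $\theta_i$ to a fine finite grid at a cost $O(1)$. As $N$ is arbitrary, \eqref{eq:balance} and \eqref{eq:mutual} give
\[
I(w;z)\le I(w;x)+o(n)\le I(w;\omega^-)+o(n)=o(n).
\]

\textbf{Step 4.} Given the digits between two times, the positions at those times determine each other. So the chain rule and $T$-invariance give
\[
I(w;z)=\sum_{j=0}^{n-1}I(\omega_j;z\mid\omega_{j+1},\dots,\omega_{n-1})=\sum_{j=0}^{n-1}I(\omega_{-1};x\mid\omega_0,\dots,\omega_{j-1}).
\]
The last summands converge to $I(\omega_{-1};x\mid\omega^+)$, which must therefore vanish. In the same way,
\[
I(\omega_{-n},\dots,\omega_{-1};x\mid\omega^+)=n\,I(\omega_{-1};x\mid\omega^+)=0
\]
for all $n$. Thus $x$ and $\omega^-$ are independent given $\omega^+$.
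\end{proof}

\subsection{The drift argument}
As in \cite[Prop.~3.1]{CWY}, we find two points of a compact set of large measure whose displacement has a definite size, and obtain invariance in the limit.

\begin{thm}[Weak classification]\label{thm:class}
If $\nu$ is adapted, then almost every $\nu_\omega$ is $U$-invariant. Consequently the probability measure
\[
\bar\nu=\frac1\lambda\int_\Omega\int_0^{t_{\omega_0}}g_tu_{\theta(\omega)}\nu_\omega\,dt\,d\PP(\omega)
\]
is $AU$-invariant.
\end{thm}

\begin{proof}
Let $\Lambda_\omega=\{y\in\R^d:u_y\nu_\omega=\nu_\omega\}$. This is a closed subgroup, and $\Lambda_{S\omega}=\rho_{\omega_0}^{-1}\Lambda_\omega$. By ergodicity its identity component is a constant subspace $\Lambda$. The distance from $\Lambda$ to $\Lambda_\omega\smallsetminus\Lambda$ is positive and is multiplied by $\rho_{\omega_0}^{-1}>1$ at each step. By Poincar\'e recurrence it is infinite, so $\Lambda_\omega=\Lambda$ almost surely.

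Suppose $\Lambda\ne\R^d$. Choose $\delta$ with $\E\kappa_{2\delta}<1/8$, and $k$ such that the first $k$ digits determine $\theta$ to within $\delta$. By Lusin's theorem there is a compact set $\mathcal K$ of pasts, of measure greater than $7/8$, on which $\omega^-\mapsto\nu_\omega$ is continuous and $\Lambda_\omega=\Lambda$.

For $n$ a large multiple of $k$, let $\mathcal G_n$ be the $\sigma$-algebra generated by $t_{w_n}$ and $(\omega_i)_{i\ge n}$. Since $t_{w_n}$ takes polynomially many values, \eqref{eq:mutual} gives $I(w_n;\mathcal G_n)=o(n)$. By the chain rule there is $j=j(n)\in[n/2,n-k]$ with
\begin{equation}\label{eq:free}
I(\omega_j,\dots,\omega_{j+k-1};\mathcal G_n\mid w_j)\to0\qquad(n\to\infty).
\end{equation}
Let $\omega'$ be a conditionally independent copy of $\omega$ given $\mathcal G_n$ and $w_j$. Put $\zeta=S^j\omega$ and $\zeta'=S^j\omega'$. Both have law $\PP$. They agree in the coordinates $-j,\dots,-1$ and from $n-j$ onwards, and the two words in between have the same total time. Proposition \ref{prop:reverse} gives $\nu_{S^{n-j}\zeta}=\nu_{S^{n-j}\zeta'}$, so by \eqref{eq:pw},
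\begin{equation}\label{eq:drift}
\nu_{\zeta'}=u_y\nu_\zeta,\qquad y=\theta(\zeta)-\theta(\zeta').
\end{equation}

By \eqref{eq:free} and Pinsker's inequality, the law of the first $k$ digits of $\zeta$ given $\omega'$ is on average within $o(1)$, in total variation, of their law given $w_j$. The latter is an average of their laws given $\zeta^-$. Since $\theta(\zeta')+\Lambda$ lies in a hyperplane,
\[
\PP\big(\dist(y,\Lambda)<\delta\big)\le\E\kappa_{2\delta}+o(1).
\]
So for each large $n$ there are $\zeta,\zeta'$ satisfying \eqref{eq:drift}, with both pasts in $\mathcal K$ and with $\dist(y,\Lambda)\ge\delta$. The vectors $y$ are bounded and $j\to\infty$. Along a subsequence, the two pasts converge to the same point of $\mathcal K$, and $y$ converges to some $y_\infty\notin\Lambda$. By continuity $u_{y_\infty}$ fixes the measure attached to that point, contradicting the choice of $\mathcal K$.

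Hence $\Lambda=\R^d$, and $\bar\nu$ is $U$-invariant. It is $A$-invariant because now $\nu_{S\omega}=g_{t_{\omega_0}}\nu_\omega$.
\end{proof}

\begin{remark}\label{rem:rank}
Rank one is used through \eqref{eq:equiv} and Lemma \ref{lem:poly}. In higher rank the derivative involves the Kontsevich--Zorich cocycle, and our argument does not exclude that it contracts the volume of a fixed subspace for $\sigma$-almost every $\theta$.
\end{remark}

\section{Nondivergence and time spent near singular sets}\label{sec:passage}
Fix $q\in X$ lying in no singular set. A \emph{trajectory} is a sequence of random points $x_k\in Gq$, $k\ge0$, such that $x_k$ is a function of $\omega_0,\dots,\omega_{k-1}$ and
\[
x_{k+1}=h_kp_{\omega_k}x_k,\qquad h_k\in G,\quad h_k\to e\ \text{ uniformly in }\omega.
\]
Let $\bar X=X\cup\{\infty\}$ be the one-point compactification. The \emph{limit measures} of the trajectory are the weak-$*$ accumulation points of $\frac1N\sum_{k<N}\delta_{(S^k\omega,x_k)}$ on $\Omega\times\bar X$. For $Y\subset\bar X$ we abbreviate $\nu(\Omega\times Y)$ to $\nu(Y)$.

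We use the law of large numbers for martingale differences in the following form. If $n$ is fixed and the variables $Z_k$ are uniformly bounded and depend only on $(\omega_i)_{i<k+n}$, then almost surely
\begin{equation}\label{eq:lln}
\frac1N\sum_{k<N}\big(Z_k-\E[Z_k\mid(\omega_i)_{i<k}]\big)\to0.
\end{equation}

\subsection{Singular sets}

\begin{lem}[Frequency of passage]\label{lem:passage}
Let $X'$ be $X$ or $\bar X$. Let $\Phi:X'\to[0,\infty]$ be continuous, finite at $q$, and satisfy $|\Phi(gx)-\Phi(x)|\le C\dist(g,e)$ whenever $\Phi(x)<\infty$. Let $Y=\{\Phi=\infty\}$ and let $Y_0\subset Y$ be Borel. Suppose there are $c>0$, open sets $O_n\supset Y_0$ and functions $\ve_n(\omega^-)$ with $\E\ve_n\to0$, such that
\begin{equation}\label{eq:repel}
\PP\big(\Phi(p_{w_n}x)>\Phi(x)-cn\mid\omega^-\big)\le\ve_n(\omega^-)\quad\text{for all }x\in O_n\smallsetminus Y.
\end{equation}
Then almost surely, each limit measure $\nu$ with $\nu(X')=1$ and $\nu(Y\smallsetminus Y_0)=0$ has $\nu(Y)=0$.
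\end{lem}

\begin{proof}
Fix $n$. Call $k$ bad if $x_k\in O_n$ and the event in \eqref{eq:repel} occurs for $x_k$ and $S^k\omega$. By \eqref{eq:lln} and the ergodic theorem, the bad times almost surely have upper density at most $\E\ve_n$.

Enlarge $C$ so that $\Phi$ changes by at most $Cn$ in $n$ steps. For $R>0$ let $\Phi_R=\max(\Phi,R)$. Put $O'=O_n\cap\{\Phi>R+Cn\}$, which is open, and $F=\{\Phi\ge R-Cn\}\smallsetminus O'$, which is closed. As $k\to\infty$,
\[
\frac{\Phi_R(x_{k+n})-\Phi_R(x_k)}n\le-c\mathbf 1_{O'}(x_k)+(c+C)\mathbf 1_{k\text{ bad}}+C\mathbf 1_F(x_k)+o(1).
\]
The partial sums of the left side are bounded below. Averaging along a sequence which defines $\nu$, we obtain
\[
c\,\nu(Y)\le(c+C)\,\E\ve_n+C\,\nu(\{R-Cn\le\Phi<\infty\}).
\]
Let $R\to\infty$ and then $n\to\infty$.
\end{proof}

We will verify \eqref{eq:repel} with the following observation. Let $v$ be a unit vector in $\bigwedge^i\R^{d+1}$, where $1\le i\le d$, or in a sum of copies of the standard representation. The flow $g_t$ has exactly one positive weight there, and it is at least $1$. The corresponding component of $u_\theta v$ is an affine function of $\theta$ whose coefficients have total size comparable to $1$. For bounded $\theta$, this component has norm at least $\delta$ outside the $C\delta$-neighborhood of some hyperplane. With $c_0=\frac13\min_it_i$, \eqref{eq:pw} gives, for large $n$ and all $v\ne0$,
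\begin{equation}\label{eq:expand}
\PP\big(|p_{w_n}v|<e^{c_0n}|v|\mid\omega^-\big)\le\kappa_{e^{-c_0n}}(\omega).
\end{equation}
The mean of the right side tends to $0$ by Lemma \ref{lem:diffuse}.

\begin{prop}\label{prop:singular}
In case (a), almost surely each limit measure with $\nu(X)=1$ gives zero mass to every singular set.
\end{prop}

\begin{proof}
There are countably many singular sets, and we argue by induction on their dimension. Let $Y$ be one of them and let $Y_0$ be its set of regular points. By induction $\nu(Y\smallsetminus Y_0)=0$. Put $\Phi=\log^+(1/\dist(\cdot,Y))$.

At a regular point, the tangent space of $Y$ is the sum of the Lie algebra of $G$ and a $G$-invariant subspace of $\mathfrak R$. The normal space is thus a sum of standard representations. Fix $n$. If $x$ is close enough to a regular point and has normal displacement $v$, then by \eqref{eq:equiv},
\[
\big|\Phi(p_wx)-\Phi(x)+\log(|p_wv|/|v|)\big|\le1
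\]
for all words $w$ of length $n$. So \eqref{eq:expand} gives \eqref{eq:repel}, and Lemma \ref{lem:passage} applies.
\end{proof}

\subsection{Nondivergence}
Two saddle connections \emph{cross} if they are distinct and their interiors meet. Let $M$ be the largest number of pairwise noncrossing saddle connections on a surface in the stratum. Let $\ell_j(x)$ be the least $\ell$ such that $x$ has $j$ pairwise noncrossing saddle connections of length at most $\ell$. Thus $\ell_1=\sys$ is the systole and $\ell_{M+1}=\infty$. The following fact goes back to \cite{KMS}.

\begin{lem}[{\cite[\S6]{MW}}]\label{lem:isolated}
There are $\rho,C_1>0$, depending only on the stratum, with the following property. If $\ell_j(x)<\rho$, then $x$ has a saddle connection $\gamma$ with $|\gamma|\le\ell_j(x)$ such that $\ell_{j+1}(x)\le C_1(\ell_j(x)+|\gamma'|)$ for every saddle connection $\gamma'$ crossing $\gamma$.
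\end{lem}

\begin{prop}\label{prop:tight}
Almost surely each limit measure has $\nu(X)=1$.
\end{prop}

\begin{proof}
We may assume $X$ is noncompact, and we apply Lemma \ref{lem:passage} with $Y=Y_0=\{\infty\}$.

\textbf{Cases (b) and (c).} In case (c) put $n_i=i(d+1-i)$. Give a primitive sublattice $\Lambda$ of rank $1\le i\le d$ and covolume $|\Lambda|$ the value $-n_i^{-1}\log|\Lambda|$. Let $\Phi$ be the maximum of these values and $0$. If $\Phi(x)$ is large, only sublattices of value at least $\Phi(x)-Cn$ can realize $\Phi(p_wx)$ for a word of length $n$.

Suppose there are two such sublattices $\Lambda\ne\Lambda'$ of the same rank $i$. Their intersection and sum have ranks $i\mp j$ with $j\ge1$, and $n_{i-j}+n_{i+j}\le2n_i-2$. So the inequality $|\Lambda\cap\Lambda'|\,|\Lambda+\Lambda'|\le|\Lambda|\,|\Lambda'|$ gives
\[
2n_i(\Phi(x)-Cn)\le(2n_i-2)\Phi(x).
\]
This fails when $\Phi(x)$ is large in terms of $n$. Hence at most $d$ sublattices matter, and \eqref{eq:repel} follows from \eqref{eq:expand}.

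In case (b) put $\Phi(g\Gamma)=\log^+\max_v|gv|^{-1}$, where $v$ runs over discrete $\Gamma$-orbits in $\R^2\smallsetminus\{0\}$, one for each cusp. Nonproportional vectors in this set span an area bounded below. So when $\Phi$ is large only one vector matters, and \eqref{eq:expand} applies again.

\textbf{Case (a).} Let $\Phi=\log^+(1/\sys)$, $s=\dim\sigma$ and $t=\lambda n$. Fix $\ve=s\lambda/(20M)$. Let $E_n$ be the set of $\theta$ such that
\[
e^{-\ve n}r^s\le\sigma(B(\theta,r))\le e^{\ve n}r^s\quad\text{for all }r\in[e^{-2t},1].
\]
By exact dimensionality, $\sigma(E_n)\to1$. We claim that if $n$ is large and $e^t\sys(x)<\rho$, then
\begin{equation}\label{eq:claim}
\sigma\big(\{\theta\in E_n:\sys(g_tu_\theta x)<e^{t/2}\sys(x)\}\big)\le Ce^{-3\ve n}.
\end{equation}

Put $K=e^{t/(4M)}$ and $\delta_j=K^{j-1}e^{t/2}\sys(x)$. Write $|\gamma|_\theta$ for the length of $\gamma$ on $g_tu_\theta x$. For $\theta$ in the set \eqref{eq:claim}, take the largest $j$ with $\ell_j(g_tu_\theta x)\le\delta_j$. By Lemma \ref{lem:isolated} there is $\gamma$ with
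\begin{equation}\label{eq:iso}
|\gamma|_\theta\le\delta_j,\qquad|\gamma'|_\theta>\frac{K\delta_j}{2C_1}\quad\text{for all $\gamma'$ crossing $\gamma$.}
\end{equation}
Fix $j$. For each $\gamma$ which satisfies \eqref{eq:iso} at some point of $E_n$, choose such a point $\theta_\gamma$. Let $(x_\gamma,y_\gamma)$ be its holonomy on $x$, and put $v_\gamma=e^t|y_\gamma|$. The function $|\gamma|_\theta$ is $v_\gamma$-Lipschitz, and it exceeds $\delta_j$ outside the interval $I_\gamma$ of radius $2\delta_j/v_\gamma$ about $\theta_\gamma$. Let $J_\gamma$ be the concentric interval of radius $K\delta_j/(8C_1v_\gamma)$.

Both radii lie in $[e^{-2t},1]$. Indeed $e^{-t}|y_\gamma|\le\delta_j$ gives the lower bound. Also $|x_\gamma+\theta_\gamma y_\gamma|\le e^{-t/4}\sys(x)$ forces $|y_\gamma|\ge\sys(x)/C$, so the radii are $O(e^{-t/4})$. It follows that
\[
\sigma(I_\gamma)\le CK^{-s}e^{2\ve n}\sigma(J_\gamma)=Ce^{-3\ve n}\sigma(J_\gamma).
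\]
If $J_\gamma$ meets $J_{\gamma'}$ and $J_{\gamma'}$ is the longer interval, then $|\gamma'|_{\theta_\gamma}\le\delta_j+K\delta_j/(4C_1)$. By \eqref{eq:iso}, $\gamma'$ does not cross $\gamma$. So each point lies in at most $M$ of the intervals $J_\gamma$. Summing over $\gamma$ and $j$ proves \eqref{eq:claim}.

It remains to condition on the past. Call a word $w$ of length $n$ good for $\omega^-$ if
\[
|t_w-t|\le\ve n,\qquad\PP(\theta\in E_n\mid w)\ge\tfrac12,\qquad\PP(w\mid\omega^-)\le e^{\ve n}\PP(w).
\]
The word $w_n$ is good with probability tending to $1$. For the last condition this follows from \eqref{eq:mutual} and Markov's inequality, since the negative part of $\log(\PP(w\mid\omega^-)/\PP(w))$ has mean at most $1$.

Suppose $w$ is good and $\Phi(p_wx)>\Phi(x)-t/4$. By \eqref{eq:pw}, every $\theta$ whose digits begin with $w$ satisfies the systole inequality in \eqref{eq:claim}. So these words have total probability at most $2Ce^{-3\ve n}$, and total conditional probability at most $2Ce^{-2\ve n}$. This gives \eqref{eq:repel} with $c=\lambda/4$ and
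\[
\ve_n(\omega^-)=\PP(w_n\text{ is not good}\mid\omega^-)+2Ce^{-2\ve n}.\qedhere
\]
\end{proof}

\section{From weak classification to genericity}\label{sec:generic}

\begin{thm}[Genericity]\label{thm:main}
Let $\M$ be as in (a), (b) or (c). Let $\sigma$ be a nondegenerate digit measure on $\R^d$ and let $f$ be a $C^1$ diffeomorphism of $\R^d$. Then for every $q\in\M$ and $\sigma$-almost every $\theta$,
\[
\frac1T\int_0^TF(g_tu_{f(\theta)}q)\,dt\ \xrightarrow[T\to\infty]{}\ \int F\,dm_{\overline{Gq}}\qquad\text{for all }F\in C_c(\M).
\]
\end{thm}

\begin{proof}
Invariant subvarieties of a rank one subvariety have rank one, so we may assume $\M=\overline{Gq}$. Lift $q$ and $F$ to $X$. Composing $f$ with a reflection and reflecting $\sigma$ if necessary, we may assume $\det Df>0$.

\textbf{Step 1.} We construct a trajectory. Put
\[
J(\theta)=(\det Df(\theta))^{-1/(d+1)}\begin{pmatrix}Df(\theta)&0\\0&1\end{pmatrix}\in G.
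\]
This matrix commutes with $A$ and conjugates $u_y$ to $u_{Df(\theta)y}$. Write $\theta_k=\theta_{w_k}$ and $T_k=t_{w_k}$, and define
\[
x_k=J(\theta_k)^{-1}g_{T_k}u_{f(\theta_k)}q.
\]
We have
\[
\theta_{k+1}-\theta_k=e^{-(d+1)T_k}c_{\omega_k},\qquad\theta(\omega)-\theta_k=e^{-(d+1)T_k}\theta(S^k\omega).
\]
Since $Df$ is uniformly continuous on bounded sets, it follows that
\begin{equation}\label{eq:track}
x_{k+1}=h_kp_{\omega_k}x_k,\qquad g_{T_k}u_{f(\theta(\omega))}q=h_k'\,J(\theta(\omega))\,u_{\theta(S^k\omega)}x_k,
\end{equation}
where $h_k,h_k'\to e$ uniformly. In particular $(x_k)$ is a trajectory.

\textbf{Step 2.} We show that almost surely each limit measure $\nu$ is adapted. It is $T$-invariant by \eqref{eq:track}, has marginal $\PP$ by the ergodic theorem, and is carried by $X$ by Proposition \ref{prop:tight}.

Let $w$ be a word, let $\mathbf 1_w$ be the indicator that the future begins with $w$, and let $\Psi(\omega^-,x)$ be continuous with compact support. By \eqref{eq:lln}, the function
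\[
\big(\mathbf 1_w(\omega)-\PP(w\mid\omega^-)\big)\Psi(\omega^-,x)
\]
almost surely averages to zero along $(S^k\omega,x_k)$. Approximate $\PP(w\mid\cdot)$ in $L^1(\PP)$ by continuous functions, and apply the ergodic theorem to the errors. This shows that the displayed function has $\nu$-integral zero. Taking all $w$ and a countable dense set of $\Psi$, we conclude that the law of $\omega^+$ given $(\omega^-,x)$ does not depend on $x$.

\textbf{Step 3.} By Theorem \ref{thm:class}, $\bar\nu$ is $AU$-invariant. In case (a) it gives no mass to singular sets, by Proposition \ref{prop:singular} and the $G$-invariance of these sets. By Theorem \ref{thm:EM} and the paragraph after it, $\bar\nu$ projects to $m_\M$ in all three cases.

Fix a typical $\omega$, and put $\theta=\theta(\omega)$ and $J=J(\theta)$. Define a continuous compactly supported function on $\Omega\times X$ by
\[
\tilde F(\zeta,x)=\int_0^{t_{\zeta_0}}F(Jg_tu_{\theta(\zeta)}x)\,dt.
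\]
Every limit measure satisfies $\int\tilde F\,d\nu=\lambda\int F(Jx)\,d\bar\nu(x)=\lambda\int F\,dm_\M$. By \eqref{eq:track},
\[
\frac1N\int_0^{T_N}F(g_tu_{f(\theta)}q)\,dt=\frac1N\sum_{k<N}\tilde F(S^k\omega,x_k)+o(1)\longrightarrow\lambda\int F\,dm_\M.
\]
Since $T_N/N\to\lambda$ and the gaps $T_{N+1}-T_N$ are bounded, the theorem follows.
\end{proof}

\section{Measures invariant under multiplication by an integer}\label{sec:host}
We identify $\R^d/\Z^d$ with $[0,1)^d$.

\begin{thm}\label{thm:host}
Let $b\ge2$ be an integer and let $\sigma$ be an ergodic $\times b$-invariant probability measure on $\R^d/\Z^d$. Suppose that its image under every nontrivial continuous homomorphism $\R^d/\Z^d\to\R/\Z$ has positive entropy. Let $\M$ be as in (a), (b) or (c), and let $f$ be a $C^1$ diffeomorphism of $\R^d$. Then for every $q\in\M$, the point $u_{f(\theta)}q$ is generic for $\sigma$-almost every $\theta$.
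\end{thm}

For $d=1$ these homomorphisms are finite-to-one, so the hypothesis just says that $\sigma$ has positive entropy.

\begin{proof}
The base $b$ expansion exhibits $\sigma$ as a digit measure. By Theorem \ref{thm:main}, it suffices to show that it is nondegenerate. Put $k_n=b^n\theta_{w_n}\in\Z^d$. Since $k_{n+m}=b^mk_n+k_m\circ S^n$, for each rational subspace $W\subset\R^d$ we may define
\[
h(W)=\lim_n\tfrac1nH(k_n\bmod W)=\inf_n\tfrac1nH(k_n\bmod W).
\]
If $W$ is proper, some nonzero integer functional vanishes on it, so $h(W)>0$ by hypothesis.

We claim that $h$ is bounded away from zero on proper rational subspaces. Otherwise, let $j<d$ be the least dimension in which its infimum is zero. Then $j\ge1$, and $h\ge h_0>0$ in smaller dimensions. Since $h(W\cap W')\le h(W)+h(W')$, at most one $j$-dimensional subspace has $h<h_0/2$. That subspace would have $h=0$, a contradiction.

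Now suppose that $\xi\ne0$ is a functional and $\xi(\theta)$ has entropy dimension zero. We have $\xi(k_n)=b^n\xi(\theta(\omega))-\xi(\theta(S^n\omega))$. So the entropy of $\xi(k_n)$ at resolution $b^{-dn}$ is $o(n)$. At this resolution $\xi(k_n)$ determines $k_n$ modulo
\[
W_n=\operatorname{span}\{k\in\Z^d:\|k\|_\infty\le b^n,\ |\xi(k)|\le b^{-dn}\}.
\]
Any $d$ vectors in this set have an integer determinant which is $O(b^{-n})$, so $W_n$ is proper for large $n$. But $h(W_n)\le\frac1nH(k_n\bmod W_n)\to0$, contradicting the claim.
\end{proof}

\begin{cor}\label{cor:cf}
Let $\sigma$ and $f$ be as in Theorem \ref{thm:host}. For $\sigma$-almost every $\theta$, the vector $f(\theta)$ is neither badly approximable nor Dirichlet improvable. If $d=1$, the orbit of $f(\theta)\bmod1$ under the Gauss map equidistributes for the Gauss measure; that is, $f(\theta)$ has a normal continued fraction expansion.
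\end{cor}

\begin{proof}
Apply Theorem \ref{thm:host} in case (c) with $q=\Z^{d+1}$. If $y$ is badly approximable or Dirichlet improvable, then $g_tu_y\Z^{d+1}$ eventually avoids a nonempty open set \cite{KW}, so $u_y\Z^{d+1}$ is not generic. For $d=1$, genericity of $u_y\Z^2$ implies equidistribution of $y$ under the Gauss map \cite[\S13]{SW}.
\end{proof}

\end{document}
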